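# Triangle detection in CONGEST needs Ω(log n / log log n) rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that randomized triangle detection in the CONGEST model requires Ω(log n / log log n) rounds. This improves exponentially on the best previous bound, the Ω(log log n) of Assadi and Sundaresan. The bound holds on planar networks, and for detecting any fixed connected graph that contains a cycle. It settles the round complexity of triangle detection in planar networks, in networks of bounded degeneracy, and for a range of maximum degrees. The proof uses an interactive form of a sampling argument of Letzter and Sahasrabudhe.

## 1. Introduction

In the model CONGEST(B), the vertices of a connected $n$-vertex network have distinct identifiers from $\{1,\dots,n\}$. Each vertex knows $n$, its own identifier and those of its neighbours. In each synchronous round it may send a different message of at most $B$ bits to each neighbour. Computation is free, and both private and public coins are allowed. CONGEST is the case $B=\Theta(\log n)$. We write $\log$ for $\log_2$ and assume $n\ge4$.

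A network is *rejected* if at least one vertex rejects. An algorithm *detects* a fixed graph $H$ with error $\varepsilon$ if networks containing $H$ are rejected with probability at least $1-\varepsilon$, and all others with probability at most $\varepsilon$.

### Previous results

The round complexity of triangle detection is a well-known open problem; see [1, Open Question 1] and [4, Open Problem 2.2]. Reductions from two-party communication give polynomial lower bounds for longer cycles and many other graphs [7, 10], but they fail for triangles.

**Lower bounds.** Abboud, Censor-Hillel, Khoury and Lenzen [1] and Fischer, Gonen, Kuhn and Oshman [9] ruled out one-round algorithms. In particular, a randomized one-round algorithm needs $B=\Omega(\Delta)$ in networks of maximum degree $\Delta$ [9]. For deterministic algorithms with $B=1$, $\Omega(\log n)$ rounds are needed [9].

Assadi and Sundaresan [2] proved the first superconstant bound in CONGEST, namely $\Omega(\log\log n)$. This is still the bound reported in November 2026 [5]. They named $\Omega(\log n)$ as the realistic target and wrote that it likely requires new techniques. A lower bound of $n^{\Omega(1)}$ would imply a breakthrough in circuit complexity [8].

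**Upper bounds.** Triangles can be detected in $\tilde O(n^{1/3})$ rounds [6]. With high probability, they can also be detected in $O(\Delta/\log n+\log\log\Delta)$ rounds [11]. In networks of bounded degeneracy, cliques, 4-cycles and 5-cycles can be detected in $O(\log n)$ rounds [12]. Every fixed tree can be detected in $O(1)$ rounds in all networks [12].

### New results

We say that a graph is *$H$ with trees attached* if it is obtained by identifying each vertex of $H$ with a vertex of a separate tree.

**Theorem 1.** *Let $H$ be a connected graph containing a cycle, and let $\varepsilon<1/2$. There is $c=c(H,\varepsilon)>0$ such that, for all $n$, $\Delta$ and $B\ge\log n$, detecting $H$ with error $\varepsilon$ in CONGEST(B) on $n$-vertex networks of maximum degree at most $\Delta$ requires at least*
$$\left\lfloor c\cdot\min\left\{\frac{\Delta}{B},\ \frac{\log n}{\log B}\right\}\right\rfloor$$
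*rounds. This holds even if the network is promised to be either a tree or $H$ with trees attached.*

Together with the algorithms of [11, 12] quoted above, this gives the following.

**Corollary 2.** *In CONGEST:*

1. *Triangle detection requires $\Omega(\log n/\log\log n)$ rounds.*
2. *A fixed connected graph can be detected in $O(1)$ rounds if it is a tree, and otherwise requires $\Omega(\log n/\log\log n)$ rounds.*
3. *If $\log n\cdot\log\log\log n\le\Delta\le\log^2 n/\log\log n$, the randomized complexity of triangle detection in networks of maximum degree $\Delta$ is $\Theta(\Delta/\log n)$.*

For sparse networks we obtain the exact order of the trade-off between rounds and bandwidth.

**Theorem 3.** *Let $H$ be $C_4$, $C_5$ or a clique on at least three vertices. Fix $d$ at least the degeneracy of $H$. There is $c>0$ such that, for $\log n\le B\le n^c$, the deterministic and randomized complexities of detecting $H$ in $d$-degenerate networks are both $\Theta(\log n/\log B)$. If $H$ is planar, the same holds for planar networks.*

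In particular, triangle detection in planar networks takes $\Theta(\log n/\log\log n)$ rounds of CONGEST.

For general networks we fall short of the target in [2] by a factor $\log\log n$, and the gap to $\tilde O(n^{1/3})$ remains open. Section 6 shows that this factor cannot be gained using networks of degeneracy $o(\log n)$.

### The idea

Letzter and Sahasrabudhe [13] studied triangle-free graphs with an extension property. They sample $k$ independent vertices and then choose a common neighbour. Their expansion lemma says that any event of probability $\varepsilon$ concerning the common neighbour excludes at most a fraction $\ln(1/\varepsilon)/k$ of the values of a single sample.

We apply this principle to a vertex with $\Delta$ independent subtrees. The subtrees are the samples. The event is that a few other edges carry given transcripts, of about $s$ bits each. Such an event should bias a typical subtree by only about $s/\Delta$. We use the entropy form of the principle, which is also standard in communication complexity (see, for example, [15]). Our samples interact with their common neighbour, so we measure the bias by directed information in the sense of Massey [14].

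It follows that a vertex behaves almost as if it conducted its conversations on any few edges *one after another*. Vertices that behave exactly in this way cannot notice a cycle among themselves. Finally, we show that the approximation error is paid only once, however many rounds there are. Unlike [2], we use no round elimination, and degree $O(rB)$ suffices against $r$ rounds.

## 2. Hiding a graph among trees

In a *symmetric protocol* with $R$ rounds, all vertices run the same program. A vertex initially knows only its degree and its *seed*. The seed consists of a sample from a fixed distribution and a uniformly random numbering of the incident edges. All these random choices are independent.

In round $t$, a vertex sends a symbol from a finite alphabet $\Sigma_t$ along each incident edge. Put
$$s=2\sum_{t=1}^R\ln|\Sigma_t|.$$
The transcript of one edge has entropy at most $s$. Entropy $\operatorname{Ent}$, mutual information $I$ and relative entropy $\operatorname{KL}$ use natural logarithms.

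Fix a connected simple graph $H$ on $h\ge2$ vertices, and integers $\Delta\ge2h$ and $\ell\ge R$. A *branch* is a complete $(\Delta-1)$-ary rooted tree of height $\ell$. We attach a branch to a vertex by joining that vertex to its root. Define two graphs:

- $T$ consists of a centre $o$ with $\Delta$ branches attached.
- $H^+$ consists of $H$ with $\Delta-\deg_H(v)$ branches attached to each vertex $v$.

For $v\in V(H)$, let $U_v$ consist of $v$ and its branches, and let $E_v$ be the set of edges of $H$ at $v$. Identify $U_v$ with $o$ and $\Delta-\deg_H(v)$ of its branches in $T$. Identify $E_v$ with the remaining edges at $o$.

The *record* of $U_v$ consists of the seeds in $U_v$ and the transcripts on $E_v$. It determines everything that the vertices of $U_v$ see and do.

**Theorem 4.** *For every symmetric protocol and every $v\in V(H)$, the laws of the record of $U_v$ in $H^+$ and in $T$ have total variation distance at most $3h^3\sqrt{s/\Delta}$.*

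The proof occupies the rest of this section and the next two.

### Product formulas

List the messages on the edges of $H$ round by round, using an arbitrary fixed order within each round. A *history at time $\tau$* assigns values to the first $\tau$ messages. For a history $x$, let $x_v$ and $x_e$ be its restrictions to $E_v$ and to an edge $e$. We call these restrictions histories too.

Let $Q$ be the law of the transcripts on $E(H)$ in $H^+$. Let $P_v$ be the law of the transcripts on $E_v$ in $T$. For any such law, the probability of a history means the probability that the transcripts begin with it.

For a history $y$ on $E_v$, call the seeds of $U_v$ *consistent with $y$* if $v$ sends its messages in $y$ when fed the incoming messages in $y$. This is well defined because a message depends only on messages from earlier rounds. Let $f_v(y)$ be the probability of consistency.

Similarly, for a history $z$ on an edge $uv$, let $g_{u\to v}(z)$ be the probability that a branch put in place of $u$ sends the messages of $u$ in $z$ when fed those of $v$.

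Cut a network along some edges. By induction on the messages, a history on those edges occurs if and only if each resulting part is consistent with it. This is the usual rectangle property. The parts have independent seeds, so
$$Q(x)=\prod_{v\in V(H)}f_v(x_v),\qquad P_v(y)=f_v(y)\prod_{uv\in E_v}g_{u\to v}(y_{uv}).\tag{1}$$
Moreover, given the history, the seeds of the different parts are independent, and each part is conditioned only on its own consistency.

In particular, the conditional law of the seeds of $U_v$, given the transcripts on $E_v$, is the same in $H^+$ and in $T$. To prove Theorem 4 it therefore suffices to compare the laws of these transcripts.

For a single edge $uv\in E_v$ we also have
$$P_v(z)=g_{v\to u}(z)\,g_{u\to v}(z).\tag{2}$$
Indeed, deleting this edge from $T$ leaves a branch and a complete $(\Delta-1)$-ary tree of height $\ell+1$. Given its incoming messages, the root of either tree sends messages that depend only on vertices at depth at most $R-1$. All these vertices have degree $\Delta$, so the two trees behave identically.

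## 3. Conversations can be held one at a time

Our first lemma is the interactive form of the sampling argument.

Number the edges at $o$ in $T$ from $1$ to $\Delta$, and let $X_p$ be the transcript of edge $p$. For each round, fix which direction is listed first, using the same choice on all these edges. Let $M_{p,t}$ be the message received by $o$ on edge $p$ in round $t$. Let $A_{p,t}$ be the part of $X_p$ listed before it.

**Lemma 5.** *Let $1\le j\le\Delta$ and $Z=(X_1,\dots,X_{j-1})$. Then*
$$\sum_{t=1}^R I(Z;M_{j,t}\mid A_{j,t})\le\frac{(j-1)s}{\Delta-j+1}.$$

*Proof.* Put $M_t=(M_{p,t})_{p\ge j}$ and $A_t=(A_{p,t})_{p\ge j}$. By the rectangle property, given $A_t$, the seeds of the branches $j,\dots,\Delta$ are independent, and the law for branch $p$ depends only on $A_{p,t}$. The message $M_{p,t}$ is a function of $A_{p,t}$ and the seeds of branch $p$. Hence
$$\operatorname{Ent}(M_t\mid A_t)=\sum_{p\ge j}\operatorname{Ent}(M_{p,t}\mid A_{p,t}).$$
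Entropy is subadditive and does not increase under conditioning, so
$$\operatorname{Ent}(M_t\mid A_t,Z)\le\sum_{p\ge j}\operatorname{Ent}(M_{p,t}\mid A_{p,t},Z).$$
Subtract and sum over $t$. Since $A_{t+1}$ determines $(A_t,M_t)$, the chain rule gives
$$\sum_{p\ge j}\sum_t I(Z;M_{p,t}\mid A_{p,t})\le\sum_t I(Z;M_t\mid A_t)\le\operatorname{Ent}(Z)\le(j-1)s.$$
By symmetry, the $\Delta-j+1$ values of $p$ contribute equally. ∎

Fix $v\in V(H)$ and an ordering $e_1,\dots,e_d$ of $E_v$. A *sequential player* for $v$ is a randomized procedure that takes the role of $v$ on these edges and obeys two rules:

- It completes the whole conversation on $e_j$ before starting the one on $e_{j+1}$. Within each conversation, messages come in the listed order.
- On $e_1$ it behaves exactly like a branch.

The player may remember earlier conversations. Put $\kappa=h^2s/\Delta$.

**Lemma 6.** *For every $v$ and every ordering of $E_v$, there is a sequential player such that the law $\tilde P$ of its transcripts with independent branches satisfies $\operatorname{KL}(P_v\|\tilde P)\le\kappa$.*

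*Proof.* Write $X_j$ for the transcript of $e_j$. On $e_1$, the player simulates a branch. On $e_j$ with $j\ge2$, it draws each outgoing message from its conditional law under $P_v$, given $X_1,\dots,X_{j-1}$ and the earlier part of $X_j$. If the condition has probability zero, it sends an arbitrary message.

Apply the chain rule for relative entropy, taking the messages in the order in which the player handles them. By (2), $X_1$ has the same law under $P_v$ and $\tilde P$, so it contributes zero. All later outgoing messages contribute zero by construction.

Consider an incoming message $M_{j,t}$. Under $\tilde P$, given everything before it, it is distributed as the next message of a branch conditioned on consistency with $A_{j,t}$. By the rectangle property, this law is $P_v(M_{j,t}=\cdot\mid A_{j,t})$. The message therefore contributes
$$I(X_1,\dots,X_{j-1};M_{j,t}\mid A_{j,t}),$$
computed under $P_v$. Lemma 5, together with $d<h$ and $\Delta\ge2h$, gives
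$$\operatorname{KL}(P_v\|\tilde P)\le\sum_{j=2}^d\frac{(j-1)s}{\Delta-j+1}\le\frac{h^2}{2}\cdot\frac{2s}{\Delta}=\kappa.\qquad∎$$

A sequential player can be *truncated at time $\tau$*. On each edge, it exchanges with its real partner only the messages that belong to a history at time $\tau$. It then finishes that conversation privately, drawing the partner's messages from the conditional probabilities of a branch (arbitrarily if these are undefined). It then moves to the next edge.

For a history $y$ on $E_v$ at time $\tau$, let $\varphi(y)$ be the probability that the truncated player sends its messages in $y$ when fed the incoming ones. When the real partners are independent branches, truncation does not change the law of the completed conversations. Thus
$$\tilde P(y)=\varphi(y)\prod_{uv\in E_v}g_{u\to v}(y_{uv}).\tag{3}$$

For each $a\in V(H)$, fix an ordering of $E(H)$ in which the edges of $E_a$ come first. For each $v\ne a$, apply Lemma 6 to the induced ordering of $E_v$. Call the resulting objects $\tilde P_{v,a}$ and $\varphi_{v,a}$.

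The next lemma says that, to $a$, these players look exactly like independent branches.

**Lemma 7.** *For every history $y$ on $E_a$ at time $\tau$,*
$$\sum_{x:\,x_a=y}\ \prod_{v\ne a}\varphi_{v,a}(x_v)=\prod_{ua\in E_a}g_{u\to a}(y_{ua}),$$
*where $x$ ranges over histories on $E(H)$ at time $\tau$.*

*Proof.* Place the truncated players at the vertices $v\ne a$, with independent randomness. Hold the conversations one at a time, in the chosen order of $E(H)$, and read the messages of $a$ from $y$. The left side is the probability that all replies to $a$ agree with $y$.

The conversations on $E_a$ come first. Since $H$ is simple, they involve distinct players, and each is the first conversation of its player. These players therefore reply to $a$ as independent branches, which gives the right side. ∎

## 4. The error is paid only once

Lemma 6 compares a vertex with a sequential player when its partners are branches. In $H^+$ the partners are not branches, and we do not yet know that they resemble branches. We avoid this circularity by discounting a history as soon as one of the comparisons deteriorates.

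Let $y$ be a history on $E_v$ at time $\tau$, and let $y^\sigma$ be its prefix at time $\sigma$. If $P_v(y)>0$, define
$$w_v(y)=\min_{a\ne v}\ \min_{0\le\sigma\le\tau}\frac{\tilde P_{v,a}(y^\sigma)}{P_v(y^\sigma)}.$$
Otherwise put $w_v(y)=0$.

Write $X^\tau$ for the random history at time $\tau$. Put $w_v^\tau=w_v(X_v^\tau)$, and let $w_v^*$ be the final value. The weight $w_v^\tau$ starts at $1$, is nonnegative and never increases. It changes only when $v$ sends or receives a message on $E_v$.

By (1) and (3), we have $f_v(y)w_v(y)\le\varphi_{v,a}(y)$ for every $y$ and every $a\ne v$. Hence, by (1) and Lemma 7,
$$\sum_{x:\,x_a=y}Q(x)\prod_{v\ne a}w_v(x_v)\le f_a(y)\prod_{ua\in E_a}g_{u\to a}(y_{ua})=P_a(y).$$
Equivalently, for every $a$, every $\tau$ and every function $F\ge0$,
$$\mathbb E_Q\Big[F(X_a^\tau)\prod_{v\ne a}w_v^\tau\Big]\le\mathbb E_{P_a}\big[F(X_a^\tau)\big].\tag{4}$$

We now show that little weight is lost, first in $T$ and then in $H^+$.

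**Lemma 8.** *For every $v$, we have $\mathbb E_{P_v}[1-w_v^*]\le2(h-1)\sqrt{2\kappa}$.*

*Proof.* Fix $a\ne v$ and $0<\delta<1$. Let $\mathcal B$ be the set of complete histories $y$ on $E_v$ having a prefix with
$$\tilde P_{v,a}(y^\sigma)<(1-\delta)P_v(y^\sigma).$$
Put $p=P_v(\mathcal B)$ and $q=\tilde P_{v,a}(\mathcal B)$. Partitioning $\mathcal B$ according to the shortest such prefix shows that $q\le(1-\delta)p$. If $p>0$, Lemma 6 and the data processing inequality give
$$\kappa\ge p\ln\frac pq+(1-p)\ln\frac{1-p}{1-q}=\int_q^p\frac{p-t}{t(1-t)}\,dt\ge\frac{(p-q)^2}{2p}\ge\frac{\delta^2p}{2}.$$
So $p\le\min\{1,2\kappa/\delta^2\}$. A union bound over $a$ now gives
$$\mathbb E_{P_v}[1-w_v^*]=\int_0^1P_v(w_v^*<1-\delta)\,d\delta\le(h-1)\int_0^\infty\min\{1,2\kappa/\delta^2\}\,d\delta=2(h-1)\sqrt{2\kappa}.\qquad∎$$

**Lemma 9.** *Let $W^\tau=\prod_vw_v^\tau$, and let $W^*$ be its final value. Then*
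$$\mathbb E_Q[1-W^*]\le\sum_v\mathbb E_{P_v}[1-w_v^*].$$

*Proof.* Suppose that message number $\tau$ goes from $u$ to $v$. Only the weights of $u$ and $v$ can change, so
$$W^{\tau-1}-W^\tau=(w_u^{\tau-1}-w_u^\tau)\prod_{z\ne u}w_z^{\tau-1}+(w_v^{\tau-1}-w_v^\tau)\prod_{z\ne v}w_z^\tau.$$

The difference $w_v^{\tau-1}-w_v^\tau$ is a nonnegative function of $X_v^\tau$. By (4) at time $\tau$, the second term has $Q$-expectation at most $\mathbb E_{P_v}[w_v^{\tau-1}-w_v^\tau]$.

For the first term, observe that appending a message from $u$ to $v$ changes neither $f_v$ nor $g_{v\to u}$. Let $y=X_u^{\tau-1}$. By (1), given the entire history at time $\tau-1$, the next message equals $m$ with probability $f_u(y,m)/f_u(y)$. This holds under both $Q$ and $P_u$. Define
$$F(y)=\sum_m\frac{f_u(y,m)}{f_u(y)}\big(w_u(y)-w_u(y,m)\big)\ge0,$$
with $F(y)=0$ if $f_u(y)=0$. By (4) at time $\tau-1$, the $Q$-expectation of the first term is
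$$\mathbb E_Q\Big[F(X_u^{\tau-1})\prod_{z\ne u}w_z^{\tau-1}\Big]\le\mathbb E_{P_u}[F(X_u^{\tau-1})]=\mathbb E_{P_u}[w_u^{\tau-1}-w_u^\tau].$$
Summing over $\tau$ proves the lemma. ∎

**Proof of Theorem 4.** Fix $a\in V(H)$ and an event $\mathcal E$ concerning the transcripts on $E_a$. Since $W^*\le\prod_{v\ne a}w_v^*$, inequality (4) and Lemmas 8 and 9 give
$$Q(\mathcal E)\le\mathbb E_Q[\mathbf 1_{\mathcal E}W^*]+\mathbb E_Q[1-W^*]\le P_a(\mathcal E)+2h(h-1)\sqrt{2\kappa}.$$
The last term is at most $3h^3\sqrt{s/\Delta}$. As noted in Section 2, the same bound then holds for records. ∎

## 5. Proof of Theorem 1

It remains to handle distinct identifiers, public coins, the exact number of vertices, and error close to $1/2$.

Let $h=|V(H)|$, and put
$$\gamma=\tfrac12-\varepsilon,\qquad L=\lceil3h/\gamma\rceil,\qquad C=45h^6L^2,\qquad c=1/C.$$
Let $r=\lfloor c\min\{\Delta/B,\log n/\log B\}\rfloor$. We may assume $r\ge1$. Suppose that an $r$-round algorithm detects $H$ with error $\varepsilon$.

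Put $D=CrB$, so that $D\le\Delta$. Since $Cr\le\log n\le B$, we also have $D\le B^2$, and hence
$$D^{4r+5}\le B^{18r}\le n.\tag{5}$$

### The two networks

Form $T$ and $H^+$ with degree $D$ in place of $\Delta$ and with branch height $\ell=2r+1$. Each has at most $m=hD^{2r+2}$ vertices. Obtain a tree $H^-$ from $H^+$ by keeping only a spanning tree of $H$, together with all the branches.

A *block* consists of a copy of $T$, a copy of $H^-$, and a path $p_1,\dots,p_{r+Lm^2}$. The last vertex of the path is joined to one leaf of $T$ and one leaf of $H^-$.

Take $L$ identical blocks and join a new vertex, the *hub*, to the vertex $p_1$ of each. By (5), the number of vertices is at most
$$1+L(2m+r+Lm^2)\le5L^2m^2\le D^{4r+5}\le n.$$
Attach one more path to the hub to make the number exactly $n$. Call the resulting tree $G_0$.

Obtain $G_1$ by restoring the missing edges of $H$ in block 1, and call this copy of $H$ the *core*. Then $G_1$ is $H$ with trees attached. Both networks have maximum degree at most $D$.

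Run the algorithm on both networks with the same coins and the same uniformly random assignment of identifiers. We will prove that
$$\Pr(G_1\text{ is rejected and }G_0\text{ is not})\le\gamma.\tag{6}$$
Correctness makes this probability at least $1-2\varepsilon=2\gamma$, so (6) gives a contradiction.

### Localizing the rejection

The output of a vertex is determined by the public coins and the initial states of the vertices within distance $r$. An initial state consists of an identifier, the neighbours' identifiers and private coins. Thus vertices at distance more than $r$ from the core give the same output in both networks.

Define the following events.

- $\mathcal A$: no vertex in blocks $2,\dots,L$ rejects. This is the same event in both networks.
- $\mathcal R_v$, for $v$ in the core: in $G_1$, some vertex of $U_v$ within distance $r$ of $v$ rejects.
- $\mathcal R$: in $G_0$, some vertex within distance $r$ of the centre of the copy of $T$ in block 1 rejects.

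The event in (6) is contained in $\bigcup_v(\mathcal R_v\cap\mathcal A)$.

In $G_0$, the $L$ events "block $i$ is the only block containing a rejecting vertex" are disjoint. By symmetry they are equally likely. Therefore
$$\Pr(\mathcal R\cap\mathcal A)\le1/L.\tag{7}$$

### Comparing $\mathcal R_v$ with $\mathcal R$

Let the *pool* be block 1 without $p_1,\dots,p_r$. Condition on the public coins and on all identifiers and private coins outside the pool. Call this information $\omega$.

Every vertex of another block is at distance at least $r+2$ from the pool, so $\omega$ determines $\mathcal A$. Given $\omega$, the identifiers in the pool are a uniformly random arrangement of a fixed set $S$ with $|S|\ge Lm^2$.

Define a symmetric protocol with $R=r+1\le\ell$ rounds. Each vertex independently draws private coins and a uniform identifier from $S$. In the first round it sends this identifier to its neighbours. It then runs the given algorithm, using the value $n$ and the public coins fixed by $\omega$. If it sees repeated identifiers in the first round, or reaches a situation in which the algorithm is undefined, it sends empty messages from then on and accepts. For this protocol,
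$$s\le2\ln n+2r(B+1)\ln2\le5rB.$$

Run the protocol on $H^+$ and on $T$ by themselves. Let $\rho_v$ and $\rho$ be the probabilities of the events corresponding to $\mathcal R_v$ and $\mathcal R$. The first event is determined by the record of $U_v$. Under the identification of $U_v$ with part of $T$, it implies the second. Theorem 4 therefore gives
$$\rho_v\le\rho+3h^3\sqrt{5rB/D}=\rho+1/L.$$

On either graph, the independent identifiers are distinct except with probability at most $m^2/(2|S|)\le1/(2L)$. Conditioned on being distinct, they have the same law as the identifiers on the corresponding copy in block 1, given $\omega$.

Each copy meets the rest of its network only at a leaf at distance $2r+2$ from the core or the centre. This attachment cannot affect the outputs in question. Hence
$$|\Pr(\mathcal R_v\mid\omega)-\rho_v|\le\frac1{2L},\qquad|\Pr(\mathcal R\mid\omega)-\rho|\le\frac1{2L}.$$
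It follows that $\Pr(\mathcal R_v\mid\omega)\le\Pr(\mathcal R\mid\omega)+2/L$.

Integrate over those $\omega$ for which $\mathcal A$ holds, and use (7). This gives $\Pr(\mathcal R_v\cap\mathcal A)\le3/L$. Summing over the $h$ vertices of the core bounds the left side of (6) by $3h/L\le\gamma$. ∎

## 6. Proof of Theorem 3

The networks $G_0$ and $G_1$ have degeneracy at most that of $H$, and they are planar if $H$ is. The lower bound thus follows from Theorem 1 with $\Delta=n$.

The upper bound is the algorithm of Korhonen and Rybicki [12], run with a larger threshold in the peeling procedure of Barenboim and Elkin [3]. We include it for completeness. Planar graphs are 5-degenerate, so it suffices to treat $d$-degenerate networks.

Put $\lambda=\lceil B^{1/4}\rceil\ge2$. Let $V_0$ be the vertex set, and let $V_{i+1}$ consist of the vertices of $V_i$ with more than $2d\lambda$ neighbours in $V_i$. Since $V_i$ spans at most $d|V_i|$ edges, we have $|V_{i+1}|\le|V_i|/\lambda$. Each step takes one round, so every vertex is removed within $O(\log n/\log B)$ rounds.

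Orient each edge towards the endpoint removed later, breaking ties by identifier. This orientation is acyclic, and all out-degrees are at most $2d\lambda$.

Each vertex now sends all its neighbours its own outgoing arcs, and then the outgoing arcs of its out-neighbours. This amounts to $O(\lambda^2)$ identifiers per edge, and takes
$$O(1+\lambda^2\log n/B)=O(\log n/\log B)$$
rounds. Each vertex then knows its incident edges and every directed path of length at most two that starts at a neighbour. It rejects if these edges contain $H$.

Every copy of $H$ is seen by some vertex.

- A clique is seen by each of its vertices.
- A 4-cycle has a sink, and the opposite vertex sees the whole cycle.
- In a 5-cycle, the edges do not all point the same way around. Moving two edges at a time visits all five edges. So the cycle can be labelled $v,u,x,y,w$ in order, with $u\to x$ and $w\to y$. Whichever way $xy$ points, $v$ sees the whole cycle. ∎

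**Remark.** For triangles, only the first list of arcs is needed. In CONGEST the algorithm then takes $O(\log n/\log\lambda+d\lambda)$ rounds, for any $\lambda\ge2$ and any $d$. If $d=o(\log n)$, taking $\lambda=\lceil\sqrt{(\log n)/d}\,\rceil$ gives $o(\log n)$ rounds. An $\Omega(\log n)$ lower bound would therefore need hard instances of degeneracy $\Omega(\log n)$.
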